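\documentclass[a4paper,12pt]{amsart}

\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true, allcolors=blue]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\Bl}{\operatorname{Bl}}
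\newcommand{\ch}{\operatorname{ch}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\Prim}{\operatorname{Prim}}
\newcommand{\pt}{\operatorname{pt}}
\newcommand{\QN}{\operatorname{QN}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\td}{\operatorname{td}}
\newcommand{\tr}{\operatorname{tr}}

\title[An irrationality theorem for conic bundles]{An irrationality theorem for conic bundles of arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a standard conic bundle $X\to B$ of any dimension, with discriminant $\Delta$, is irrational when $2K_B+\Delta$ is nef, and is not even ruled if in addition $B$ is rational.
This is the nef case, in all dimensions, of the criterion conjectured by Shokurov for threefolds.
The proof combines the mirror theorem for non-split projective bundles with a bound on nilpotent elements of quantum cohomology, which we derive from quantum $K$-theory at roots of unity.
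\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The quantum cohomology of a smooth projective variety is a family of finite-dimensional algebras.
At a general parameter it splits into local factors, and mirror theorems for fiber bundles make it possible to follow these factors through geometric operations.
This has turned quantum cohomology into a tool of birational geometry.
Here are three steps in that development.
\begin{itemize}
\item
Iritani and Koto \cite{IK} proved a mirror theorem for the projectivization of an arbitrary vector bundle, and deduced that its quantum cohomology is a sum of copies of that of the base.
The mirror theorem was extended to toric bundles in \cite{Koto} and to partial flag bundles in \cite{CFK}.
\item
Iritani \cite{Iritani} proved the corresponding decomposition for blowups.
Katzarkov, Kontsevich, Pantev and Yu \cite{KKPY} used it to construct birational invariants, called \emph{atoms}, and to show that a very general cubic fourfold is irrational.
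\item
Cavenaghi, Katzarkov, Pomerleano and Zhang \cite{CKPZ} applied these ideas to conic bundles over rational surfaces.
\end{itemize}
To prove irrationality in this way one must control the quantum cohomology of every possible blowup center.
The applications surveyed in \cite{CKK} are accordingly in small dimensions, and a general bound on atoms in terms of dimension is listed there as an open problem.

Our goal is an irrationality theorem for conic bundles that holds in every dimension.
We first recall what is known.
Let $X\to B$ be a standard conic bundle with discriminant divisor $\Delta$.
Sarkisov \cite{Sarkisov} proved, in any dimension, that $X$ is irrational if $4K_B+\Delta$ is effective.
For threefolds, Shokurov \cite{Shokurov} conjectured that effectivity of $2K_B+\Delta$ suffices, and proved this over minimal rational surfaces by means of Prym varieties; see \cite{Prokhorov} for a survey.
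When $B$ is a rational surface and $2K_B+\Delta$ is nef, \cite[Theorem 3.1]{CKPZ} exhibits a local factor of the quantum cohomology of $X$ whose radical has nonzero square.
In higher dimensions, degeneration methods give results on very general members of families, as in \cite{AO}.

We work over $\C$.
Let $B$ be a smooth connected projective variety of positive dimension.
By a \emph{conic bundle} over $B$ we mean a smooth connected divisor $X\subset\PP(V)$ defined by a quadratic form $\varphi\colon\Sym^2V\to L$, where $V$ is a vector bundle of rank three and $L$ is a line bundle.
Its \emph{discriminant} $\Delta$ is the divisor of $\det\varphi$.
We call $X$ \emph{relatively minimal} if $\rho(X)=\rho(B)+1$.
Every standard conic bundle is of this kind, but we do not require $X\to B$ to be flat.
The main result is the following.

\begin{theorem}\label{thm:main}
Let $X\to B$ be a relatively minimal conic bundle such that $2K_B+\Delta$ is nef.
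Then $X$ is not rational.
If $B$ is ruled (for instance rational), then $X$ is not ruled.
\end{theorem}

\begin{remark}
On a projective space, a flag variety or a variety of Picard number one, every effective divisor is nef.
Over such bases Theorem \ref{thm:main} is therefore Shokurov's criterion in full.
For example, it applies to every standard conic bundle over $\PP^d$ with $\deg\Delta\geq2d+2$, whereas Sarkisov's theorem needs $\deg\Delta\geq4d+4$.
It also applies to Fano manifolds of every dimension at least three (Example \ref{ex:Fano}).
We do not settle the case where $2K_B+\Delta$ is effective but not nef.
If $\dim B\geq3$, a reduction to the nef case would involve singular bases, which our method does not handle.
\end{remark}

The invariant behind Theorem \ref{thm:main} is easy to describe.
Let $\QN(Y)$ be the big quantum cohomology of $Y$ at the generic parameter, restricted to algebraic classes modulo numerical equivalence.
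Let $\nu_d(Y)$ be the number of its local factors whose maximal ideal $\fm$ satisfies $\fm^d\neq0$.
The proof has two independent steps.

The first step shows that $\nu_{n-1}(X)=\nu_{n-1}(B)+1$, where $n=\dim X$ (Theorem \ref{thm:count}).
For this we add many hyperbolic planes to $\varphi$, as in \cite{Kuznetsov}.
The resulting quadric bundle has fibers of large index, and the mirror theorem gives its vertical quantum product in closed form.
This singles out one factor of the quantum cohomology.
A degree count shows that this factor could only be split by a curve on which $2K_B+\Delta$ is negative.

The second step shows that $\nu_{n-1}$ is a birational invariant of $n$-folds.
By the blowup formula, this follows from a general bound.

\begin{theorem}[Theorem \ref{thm:nilpotency}]\label{thm:intro_nilpotency}
Let $Z$ be a smooth projective variety of dimension $d$.
Then any product of $d+1$ nilpotent elements of $\QN(Z)$ is zero.
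\end{theorem}

Here we pass to a fiber product of non-split projective bundles over $Z$, whose quantum cohomology is generated by divisors.
Quantum $K$-theory at a $p$-th root of unity then supplies a Frobenius-linear functional.
Each nilpotent factor makes its value divisible by almost a full power of $p$, while the class of a point of $Z$ accounts for only $p^d$.
The idea of bounding nilpotence through $p$-curvature is due to Katz \cite{Katz}.
It has been applied to the quantum connection of monotone symplectic manifolds by Chen \cite{Chen} and by Pomerleano and Seidel \cite{PS}, using quantum Steenrod operations; a $K$-theoretic version of those operations appears in \cite{BL}.
Blowup centers need not be monotone, and we use the theorem of Givental and Tonita \cite{GT} instead.

The paper is organized as follows.
Section \ref{sec:GW} collects the facts from Gromov--Witten theory that we need.
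Section \ref{sec:conic} studies hyperbolic extensions of conic bundles.
In Section \ref{sec:main} we deduce Theorem \ref{thm:main} from Theorem \ref{thm:intro_nilpotency} and Lemma \ref{lem:local}.
These two statements are proved in Sections \ref{sec:nilpotency} and \ref{sec:proof_of_lemma}.

\section{Genus zero Gromov--Witten theory}\label{sec:GW}

In this section we define $\nu_d$ and state the results that will be quoted.

\subsection{Numerical quantum cohomology}

Let $Y$ be a smooth projective variety.
We write $N^*(Y)$ for the ring of algebraic cycles with rational coefficients modulo numerical equivalence, graded by codimension.
Curve classes are also taken modulo numerical equivalence.
Virtual classes are algebraic cycles.
Hence the quantum product of algebraic classes at an algebraic parameter is algebraic, and a Gromov--Witten invariant with algebraic insertions vanishes if one of them is numerically trivial.
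It follows that the quantum product $\star_\tau$, the quantum connection and its fundamental solution all descend to $N^*(Y)$.

By the string and divisor equations, nothing is lost by taking the parameter $\tau=\sum\tau^a\phi_a$ in $N^{\geq2}(Y)$.
The structure constants of $\star_\tau$ are then homogeneous elements of $\Q[\tau][\![Q]\!]$, where $Q$ is the Novikov variable and
\[
\deg Q^\beta=c_1(Y)\cdot\beta,\qquad \deg\tau^a=1-\deg\phi_a.
\]
We denote by $\QN(Y)$ the resulting commutative algebra over an algebraic closure of $\Frac\Q[\tau][\![Q]\!]$.
It is a product of local algebras, and we set
\[
\nu_d(Y):=\#\{\text{local factors of }\QN(Y)\text{ with }\fm^d\neq0\}.
\]
This number can be computed over any algebraically closed field into which the ring generated by the structure constants embeds.

To a homogeneous class $a\in N^*(Y)$ we attach a derivation $\partial_a$.
It is the directional derivative in $\tau$ if $\deg a\geq2$, it sends $Q^\beta$ to $(a\cdot\beta)Q^\beta$ if $\deg a=1$, and it is zero if $\deg a=0$.
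We extend $a\mapsto\partial_a$ linearly over the coefficient ring.
Let $E=c_1(Y)+\sum(1-\deg\phi_a)\tau^a\phi_a$ be the Euler field and $\mu$ the grading operator.
Flatness of the quantum connection gives
\begin{equation}\label{eqn:flat}
\partial_a(E\star)=(a-a_0)\star{}+[a\star,\mu],
\end{equation}
where $a_0$ is the component of $a$ in $N^0(Y)$.

We call $\tau(Q)\in N^*(Y)[\![Q]\!]$ \emph{admissible} if $\tau(0)\in N^{\geq2}(Y)$.
Such a series can be substituted into the quantum product and into the fundamental solution $M_Y(\tau,z)$.
The operator $M_Y=M_Y(\tau(Q),z)$ equals $e^{\tau(0)/z}$ at $Q=0$.
It satisfies $M_Y(-z)^*M_Y(z)=\operatorname{id}$ and, for a divisor $D$,
\begin{equation}\label{eqn:fundamental}
(D+z\partial_D)\circ M_Y=M_Y\circ(\widetilde{D}\star_{\tau(Q)}{}+z\partial_D),\qquad \widetilde{D}:=D+\partial_D\tau(Q).
\end{equation}

\subsection{Decomposition theorems}

Write $\LL$ for the class of the affine line in the Grothendieck ring $K_0(\mathrm{Var})$.

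\begin{proposition}\label{prop:additive}
If $Z\subset Y$ is smooth of codimension $r\geq2$, then $\nu_d(\Bl_ZY)=\nu_d(Y)+(r-1)\nu_d(Z)$.
If $V\to Z$ is a vector bundle of rank $r$, then $\nu_d(\PP(V))=r\,\nu_d(Z)$.
Consequently, $\nu_d$ extends to an additive map $K_0(\mathrm{Var})\to\Z$ such that $\nu_d(\LL x)=\nu_d(x)$.
\end{proposition}

\begin{proof}
This is the numerical form of \cite[Theorem 1.1]{Iritani} and of the decomposition theorem of \cite{IK}; compare \cite{KKPY}.
After an extension of the Novikov ring, these theorems give invertible formal changes of variables
\[
H^*(\Bl_ZY)\to H^*(Y)\oplus H^*(Z)^{\oplus(r-1)},\qquad H^*(\PP(V))\to H^*(Z)^{\oplus r}.
\]
Their differentials are isomorphisms of quantum cohomology rings, and they are covered by isomorphisms of quantum $D$-modules preserving the pairings.

The initial values of these maps are universal expressions in pullbacks, pushforwards and Chern classes.
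The maps themselves are recovered from the initial values and from the fundamental solutions of $Y$ and $Z$ by Birkhoff factorization (see Section 5 of both papers), a procedure that only composes operators and separates powers of $z$.
At algebraic parameters they therefore preserve algebraic classes.
The spaces of algebraic classes on the two sides have equal dimensions, so we obtain isomorphisms between them.
These descend to $N^*$ because the pairings are preserved.

The Novikov ring of $Z$ need not embed in the extended Novikov ring of the blowup.
However, $Q^\beta$ enters the structure constants of $Z$ only through $Q^\beta e^{\sigma\cdot\beta}$, where $\sigma\in N^1(Z)$ is among the independent variables.
These exponentials are linearly independent for distinct $\beta$, so the ring generated by the structure constants does embed.
This proves the two formulas.
The last assertion follows from Bittner's presentation of $K_0(\mathrm{Var})$ \cite{Bittner}.
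\end{proof}

\subsection{Vertical quantum cohomology of projective bundles}\label{subsec:vertical}

For a morphism $Y\to Z$, the \emph{vertical} theory is obtained by keeping only the curve classes contracted in $Z$.
The vertical quantum product with a class pulled back from $Z$ is the cup product, at every parameter.

Let $V_1,\dots,V_s$ be vector bundles on $Z$ of ranks $r_j\geq2$.
Let $\PP(V_j)$ be the bundle of lines in $V_j$, put $\xi_j=c_1(\cO(1))$, and put $f_j(x)=\sum_ic_i(V_j)x^{r_j-i}$.
We apply the mirror theorem for non-split bundles with the Novikov variables of $Z$ set to zero.
(See \cite[Theorem 3.3]{IK} or \cite[Theorem 1.1]{CFK} for $s=1$, and \cite[Theorem 5.1]{Koto} in general.)
It shows that the vertical $J$-function of $\PP(V_1)\times_Z\dots\times_Z\PP(V_s)$ at $\tau=0$ is
\begin{equation}\label{eqn:vertical_J}
\sum_{k_1,\dots,k_s\geq0}\ \prod_{j=1}^s\frac{q_j^{k_j}}{\prod_{c=1}^{k_j}f_j(\xi_j+cz)}.
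\end{equation}
Hence the vertical quantum ring at $\tau=0$ is
\begin{equation}\label{eqn:vertical_ring}
N^*(Z)[q_1,\dots,q_s,\xi_1,\dots,\xi_s]/(f_j(\xi_j)-q_j)_j\ =\ N^*(Z)[\xi_1,\dots,\xi_s].
\end{equation}

\subsection{Quantum $K$-theory at roots of unity}\label{subsec:QK}

Fix a basis $D_1,\dots,D_\rho$ of $N^1(Y)$ consisting of globally generated divisors, and write $Q^\beta=\prod_iQ_i^{D_i\cdot\beta}$.
In this subsection $\Q[\![Q]\!]$ means $\Q[\![Q_1,\dots,Q_\rho]\!]$.
The Chern character of the small $K$-theoretic $J$-function \cite{GL,Lee} is
\[
J^K(Q,w)=1+\frac{1}{1-w}\sum_{\beta\neq0}Q^\beta\ch\ev_*\Bigl(\frac{\cO^{\mathrm{vir}}_{\overline{\cM}_{0,1}(Y,\beta)}}{1-w\mathcal{L}}\Bigr)\in N^*(Y)(w)[\![Q]\!],
\]
where $\mathcal{L}$ is the cotangent line bundle.
Put $A_i=e^{-D_i}w^{Q_i\partial/\partial Q_i}$, and for $k\in\Z^\rho$ define
\[
G_k(Q,w)=\int_Y(A^kJ^K)(Q,w)\cdot J^K(Q,w^{-1})\cdot\td(Y).
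\]
We write $\Psi^p$ for the operator acting on $N^i(Y)$ as $p^i$.

\begin{theorem}[\cite{GL,GT}]\label{thm:GT}\phantom{A}
\begin{itemize}
\item[$(1)$]
$G_k(Q,w)\in\Z[w^{\pm1}][\![Q]\!]$ for all $k$.
\item[$(2)$]
There is an admissible $\tau(Q)$ with the following property.
Let $\zeta$ be a root of unity of order $p\geq1$, and put $M(Q,z)=M_Y(\tau(Q),-z)$.
Then the Laurent expansion of $J^K(Q,\zeta e^z)$ at $z=0$ lies in
\[
T_\zeta:=\Gamma_\zeta(z)\cdot\Psi^pM(Q^p,p^2z)(\Psi^p)^{-1}\bigl(N^*(Y)_\C[\![z]\!][\![Q]\!]\bigr).
\]
Here $\Gamma_\zeta\in N^*(Y)_\C(\!(z)\!)$ is an invertible class independent of $Q$, and the product $\Gamma_\zeta(z)\Gamma_{\zeta^{-1}}(-z)\td(Y)$ is a scalar which is regular and nonzero at $z=0$.
\end{itemize}
\end{theorem}

Part (1) is the Lefschetz formula of \cite{GL}, applied with the virtual structure sheaves of \cite{Lee}.
It identifies each coefficient of $G_k$ with the $\C^\times$-equivariant virtual Euler characteristic of a line bundle on a graph space $\overline{\cM}_{0,0}(Y\times\PP^1,(\beta,1))$.
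Part (2) is the adelic characterization of \cite{GT} at zero input, combined with the description recalled there of fake quantum $K$-theory in terms of the cohomological Givental cone.
Up to a scalar, $\Gamma_\zeta$ is the Euler--Maclaurin expansion of
\[
\prod_{\delta}\prod_{r\geq1}\frac{p\delta-rp^2z}{1-(\zeta e^{z})^re^{-\delta}},
\]
with $\delta$ running over the Chern roots of $T_Y$.
The series $\tau(Q)$ is obtained from $\Gamma_1^{-1}J^K$ by Birkhoff factorization, so its coefficients are algebraic classes.

We only use the following consequence.
Let $\cA=(N^*(Y)[\![Q]\!],\star_{\tau(Q)})$ and $x_i=\exp(-\widetilde{D}_i)\in\cA$.
Given $\zeta$, let $\sigma_i$ be the substitution $Q_i\mapsto\zeta Q_i$.

\begin{corollary}\label{cor:GT}
Let $\zeta$ be a root of unity of order $p\geq1$.
\begin{itemize}
\item[$(1)$]
There is an additive map $\Phi_p\colon\cA\to\C[\![Q]\!]$ with $\Phi_p(ha)=h(Q^p)\Phi_p(a)$ for $h\in\Q[\![Q]\!]$, and
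\[
\Phi_p(x^k)=G_{pk}(Q,\zeta),\qquad \Phi_p(a)|_{Q=0}=\int_Y\Psi^p(a|_{Q=0})\td(Y).
\]
\item[$(2)$]
If $\sum_kh_kx^k=0$ in $\cA$, then $\sum_kh_k(Q^p)G_{pk+l}(Q,\zeta)=0$ for all $l\in\Z^\rho$.
\item[$(3)$]
The matrix $\bigl(\sigma^{-l}G_{k+l}(Q,\zeta)\bigr)_{k,l}$ has rank at most $\dim N^*(Y)$.
\end{itemize}
\end{corollary}

\begin{proof}
By the unitarity of $M$ and the property of $\Gamma_\zeta$, the series
\[
\int_Yy\cdot J^K(Q,\zeta^{-1}e^{-z})\cdot\td(Y)
\]
has no pole at $z=0$ for $y\in T_\zeta$.
Its value at $z=0$ is a $\C[\![Q]\!]$-linear form $\lambda$ on $T_\zeta/zT_\zeta\cong N^*(Y)_\C[\![Q]\!]$, and $G_k(Q,\zeta)=\lambda(A^kJ^K)$.

For $a\in\cA$, let $a^{(p)}$ be the operator $\Psi^p\circ(a\star)|_{Q\to Q^p}\circ(\Psi^p)^{-1}$ on this module.
At $w=\zeta e^z$ we have $A_i=\sigma_i\exp(-D_i+z\partial_{D_i})$.
By \eqref{eqn:fundamental}, $A_i$ preserves $T_\zeta$ and acts on $T_\zeta/zT_\zeta$ as $\sigma_i\exp(-p^{-1}\widetilde{D}_i^{(p)})$.
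Thus $A_i^p$ acts as $x_i^{(p)}$, which gives (2).

Set $\Phi_p(a)=\lambda(a^{(p)}J^K)$.
At $Q=0$ we have $J^K=1$ and all operators involved are cup products, which gives (1).
Finally, each map $y\mapsto\sigma^{-l}\lambda(A^ly)$ is a linear form on a free module of rank $\dim N^*(Y)$.
This gives (3).
\end{proof}

\section{Conic bundles and their hyperbolic extensions}\label{sec:conic}

In this section $X\subset\PP(V)$ is a relatively minimal conic bundle of dimension $n$ over $B$, defined by $\varphi\colon\Sym^2V\to L$.
We replace it by a quadric bundle of large relative dimension and compute the vertical quantum product of the latter.

\subsection{Hyperbolic extensions}

\begin{notation}\label{notation:extension}
Fix an integer $k\geq n$ and put $m=2k+1$.
\begin{enumerate}
\item
Let $W=V\oplus(\cO_B\oplus L)^{\oplus k}$, with the $L$-valued quadratic form $\varphi(x)+\sum_{i=1}^ku_iv_i$.
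Let $\iota\colon X_k\hookrightarrow\PP(W)$ be its zero scheme and $\pi\colon X_k\to B$ the projection, whose relative dimension is $m$.
\item
Let $\eta=c_1(\cO(1))+\frac12c_1(L)$, so that $X_k$ has class $2\eta$ in $\PP(W)$.
\item
Let $\delta$ run over the Chern roots of $W$.
Since $m>\dim B$, we can write
\[
\prod_\delta\bigl(x+\delta-\tfrac12c_1(L)\bigr)=x^2f(x),
\]
where $f\in H^*(B)[x]$ is monic of degree $m$ and divisible by $x$.
The relation $\eta^2f(\eta)=0$ holds on $\PP(W)$.
\end{enumerate}
\end{notation}

A singular point of $X_k$ would satisfy $u=v=0$ and would be a singular point of $X$.
So $X_k$ is smooth.
We have $\sum_\delta(\delta-\frac12c_1(L))=-\frac12\Delta$, and adjunction gives
\begin{equation}\label{eqn:c1}
c_1(X_k)=m\eta-\pi^*\bigl(K_B+\tfrac12\Delta\bigr).
\end{equation}
Stratifying $X_k$ by the conditions $u\neq0$, $u=x=0$, and $u=0\neq x$, we find
\begin{equation}\label{eqn:class}
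[X_k]=[B]\,[\PP^{k-1}]\,(\LL^{k+2}+1)+\LL^k[X]\quad\text{in }K_0(\mathrm{Var}).
\end{equation}

\begin{lemma}\label{lem:cohomology}
There is an orthogonal decomposition
\[
N^*(X_k)=\bigoplus_{i=0}^m\eta^iN^*(B)\ \oplus\ \Prim,
\]
where $\Prim$ lies in degrees between $k+2$ and $k+n-2$.
Moreover, $\eta\cup\Prim=0$ and $\eta f(\eta)=0$ on $X_k$.
\end{lemma}

\begin{proof}
We argue in cohomology.
Since $\pi_*\eta^m=2$ and $\pi_*\eta^i=0$ for $i<m$, the sum $\bigoplus_{i=0}^m\eta^iH^*(B)$ is direct and the Poincar\'e pairing is nondegenerate on it.
Let $P$ be its orthogonal complement.
By \eqref{eqn:class}, the Poincar\'e polynomial of $P$ is $t^{2k}(P_X(t)-(1+t^2)P_B(t))$.

The sheaf $\cO_{\PP(V)}(-X)$ has no direct images on $B$, so $h^{0,2}(X)=h^{0,2}(B)$.
Relative minimality then gives $b_2(X)=b_2(B)+1$.
Hence $P_X-(1+t^2)P_B$ has no terms of degree $0$ or $2$, and by duality none of degree $2n$ or $2n-2$.
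This gives the range of degrees.

In particular $P$ vanishes in the degree of $\eta^{m+1}$.
So $P$ is the orthogonal complement of all of $\iota^*H^*(\PP(W))$, that is, $P=\ker\iota_*$.
For $\alpha\in P$ we get $2\eta\alpha=\iota^*\iota_*\alpha=0$.
Next, $\iota_*(\eta f(\eta))=2\eta^2f(\eta)=0$, so $\eta f(\eta)$ lies in $P$ and vanishes for degree reasons.
The projections onto the summands are algebraic correspondences, so all of this descends to $N^*$.
\end{proof}

\subsection{The vertical quantum product}

Let $\cB_0$ be the space $N^*(X_k)\otimes\C[q^{\pm1/2}]$ with the vertical quantum product at $\tau=0$.
Here $q$ is the Novikov variable of a line in a fiber, and $\deg q=m$.
The symbol $f(\eta)$ always refers to the cup product.

\begin{proposition}\label{prop:vertical}
The classes
\[
e_0^\pm=\frac12\pm\frac{f(\eta)}{4q}
\]
are complementary idempotents of $\cB_0$, and $\eta\star e_0^-=0$.
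\begin{itemize}
\item[$(1)$]
The factor $\cB_0^-=e_0^-\star\cB_0$ is spanned by $N^*(B)\,e_0^-$ and $\Prim$.
\item[$(2)$]
The factor $\cB_0^+=e_0^+\star\cB_0$ is spanned by the classes $\eta^ib$ $(1\leq i\leq m-1)$ and $(f(\eta)+2q)b$, for $b\in N^*(B)$.
It is isomorphic to the algebra $N^*(B)_\C[q^{\pm1/2}][x]/(f(x)-4q)$.
\end{itemize}
\end{proposition}

\begin{proof}
The line bundle $\cO(X_k)$ is convex on vertical curves.
By \eqref{eqn:vertical_J} and the quantum Lefschetz theorem \cite{CG,KKP}, the vertical $J$-function of $X_k$ at $\tau=0$ is
\[
J=\sum_{j\geq0}q^j\prod_{c=1}^j\frac{2(2\eta+(2c-1)z)}{(\eta+cz)f(\eta+cz)}=1+O(z^{-m}).
\]
Put $\mathsf{D}=\eta+zq\partial_q$.
Using $\eta f(\eta)=0$, we obtain
\[
\mathsf{D}f(\mathsf{D})J=2q(2\mathsf{D}+z)J,\qquad f(\mathsf{D})J=f(\eta)+2q+O(z^{-1}).
\]
By \eqref{eqn:fundamental}, these imply $\eta\star f(\eta\star)1=4q\eta$ and $f(\eta\star)1=f(\eta)+2q$.
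Thus $e_0^-=1-f(\eta\star)1/4q$ is killed by $\eta\star$.
It is an idempotent because $x$ divides $f(x)$.

For $\alpha\in\Prim$ we have $\eta\cup\alpha=0$ and $\deg\alpha+1<m$.
So $\eta\star\alpha=0$, and $\alpha\in\cB_0^-$.
For $i<m$, the $i$-th quantum power of $\eta$ equals $\eta^i$ by degree, so the classes listed in (2) lie in $\cB_0^+$.
The classes listed in (1) and (2) together span $\cB_0$, and the assertions follow.
\end{proof}

\section{Irrationality theorem}\label{sec:main}

We now compute $\nu_{n-1}$ of a conic bundle and deduce Theorem \ref{thm:main}.
We keep Notation \ref{notation:extension}.

By Lemma \ref{lem:cohomology}, a curve class $\beta$ on $X_k$ is determined by $\pi_*\beta$ and by $\eta\cdot\beta\in\frac12\Z$.
We write $Q^\beta=Q_B^{\pi_*\beta}q^{\eta\cdot\beta}$.
Then \eqref{eqn:c1} says that
\begin{equation}\label{eqn:degrees}
\deg q=m,\qquad \deg Q_B^\gamma=-\bigl(K_B+\tfrac12\Delta\bigr)\cdot\gamma.
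\end{equation}
By homogeneity, the structure constants of $X_k$ lie in the domain
\[
R=\C[q^{\pm1/2}][\![Q_B,\tau]\!].
\]
Let $\cB=(N^*(X_k)\otimes R,\star_\tau)$.
It specializes to $\cB_0$ at $Q_B=\tau=0$.
The idempotents $e_0^\pm$ lift uniquely to idempotents $e^\pm$ of $\cB$, which are homogeneous of degree zero.
We write $\cB=\cB^+\times\cB^-$ accordingly.

\begin{theorem}\label{thm:count}
Let $X\to B$ be a relatively minimal conic bundle of dimension $n$ such that $2K_B+\Delta$ is nef.
Then
\[
\nu_{n-1}(X)=\nu_{n-1}(B)+1.
\]
\end{theorem}

\begin{proof}
We compute $\nu_{n-1}(X_k)$ modulo $m$.
After adjoining $q^{1/m}$, the algebra $\cB_0^+$ splits into $m$ factors indexed by the roots of $x^m=4q$, by Proposition \ref{prop:vertical}~(2).
This splitting lifts uniquely to $\cB^+\otimes R[q^{1/m}]$.
Since $m$ is odd, the automorphisms of the domain $R[q^{1/m}]$ over $R$ permute the $m$ factors transitively.
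So the contribution of $\cB^+$ to $\nu_{n-1}(X_k)$ is divisible by $m$.
The other factor is described by the following lemma.

\begin{lemma}\label{lem:local}
If $2K_B+\Delta$ is nef, then $\cB^-\otimes\overline{\Frac R}$ is a local algebra.
\end{lemma}

We postpone its proof to Section \ref{sec:proof_of_lemma}.
Let $H$ be an ample class on $B$, and let $c\in R$ be the trace of $H\star$ on $\cB^-$ divided by the rank of $\cB^-$.
By the lemma, $h=(H-c)\star e^-$ is nilpotent.
At $Q_B=\tau=0$ we have $c=0$, so $h^{\star(n-1)}$ specializes to $H^{n-1}e_0^-\neq0$.
Thus $\cB^-$ contributes exactly $1$, and $\nu_{n-1}(X_k)\equiv1\pmod m$.

On the other hand, \eqref{eqn:class} and Proposition \ref{prop:additive} give
\[
\nu_{n-1}(X_k)=(m-1)\nu_{n-1}(B)+\nu_{n-1}(X).
\]
Hence $\nu_{n-1}(X)-\nu_{n-1}(B)\equiv1\pmod m$ for every odd $m\geq2n+1$, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
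By Theorem \ref{thm:intro_nilpotency}, $\nu_{n-1}$ vanishes on varieties of dimension at most $n-2$.
By weak factorization \cite{AKMW} and Proposition \ref{prop:additive}, it is therefore a birational invariant of smooth projective varieties of dimension at most $n$.
We have $\nu_{n-1}(\PP^n)=0$ and $\nu_{n-1}(X)\geq1$, so $X$ is not rational.

If $B$ is birational to $B'\times\PP^1$, then $\dim B'=n-2$ and $\nu_{n-1}(B)=0$.
So $\nu_{n-1}(X)=1$.
But $\nu_{n-1}(Y\times\PP^1)=2\nu_{n-1}(Y)$ is even for every $Y$.
Thus $X$ is not ruled.
\end{proof}

\begin{example}\label{ex:Fano}
Let $X\subset\PP^{n-1}\times\PP^2$ be any smooth divisor of bidegree $(e,2)$, with $n\geq3$ and $e\geq1$.
It is relatively minimal over $\PP^{n-1}$ by the Lefschetz theorem, and $\deg\Delta=3e$.
So $X$ is not ruled if $3e\geq2n$.
For $2n/3\leq e\leq n-1$ these are Fano manifolds.
\end{example}

\begin{example}
Let $a,b$ be forms of positive even degree on $\PP^d$, $d\geq2$, defining smooth hypersurfaces that meet transversally.
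Then $x^2=ay^2+bz^2$ defines a standard conic bundle with discriminant $ab=0$.
It is not ruled if $\deg a+\deg b\geq2d+2$.
\end{example}

\section{Nilpotent elements in quantum cohomology}\label{sec:nilpotency}

\subsection{Statement}

This section is independent of Sections \ref{sec:conic} and \ref{sec:main}.
It is devoted to the following theorem.

\begin{theorem}\label{thm:nilpotency}
If $Z$ is a smooth projective variety of dimension $d$, then $\nu_{d+1}(Z)=0$.
\end{theorem}

We may assume that $Z$ is connected.

\begin{notation}\label{notation:Y}\phantom{A}
\begin{enumerate}
\item
Choose vector bundles on $Z$ whose Chern classes, together with $N^1(Z)$, generate $N^*(Z)$.
We can arrange that they have rank at least two and globally generated duals.
Let $V_1,\dots,V_s$ be a list of them in which each bundle of rank $r$ is repeated $r$ times.
\item
Put $Y=\PP(V_1)\times_Z\dots\times_Z\PP(V_s)$ and $\ell=\dim N^*(Y)$.
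We write $\pt_Z\in N^d(Y)$ for the class of a fiber of $Y\to Z$.
\item
Let $D_1,\dots,D_\rho$ consist of a basis of $N^1(Z)$ made of very ample divisors, followed by $\xi_1,\dots,\xi_s$.
We write $Q=(Q_Z,q)$ for the corresponding variables and put $F=\Frac\Q[\![Q]\!]$.
\item
We order monomials in $Q$ lexicographically, comparing the exponents of $Q_Z$ first.
The \emph{initial coefficient} of a nonzero series is the coefficient of its smallest monomial.
\item
We use $\tau(Q)$, $\cA$, $\widetilde{D}_i$ and $x_i$ as in Section \ref{subsec:QK}.
Let $\fn$ be the nilradical of $\cA_F=\cA\otimes F$.
\end{enumerate}
\end{notation}

By Proposition \ref{prop:additive}, it is enough to prove $\nu_{d+1}(Y)=0$.

\subsection{Reduction to a ring generated by divisors}

\begin{lemma}\label{lem:reduction}\phantom{A}
\begin{itemize}
\item[$(1)$]
The $F$-algebra $\cA_F$ is generated by the $\widetilde{D}_i$, and also by the $x_i$.
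\item[$(2)$]
Every nonzero ideal of $\cA$ contains an element whose initial coefficient is a nonzero multiple of $\pt_Z$.
\item[$(3)$]
If $\fn^{d+1}=0$, then $\nu_{d+1}(Y)=0$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\cA_0=\cA/(Q_Z)$.
We filter it by degree, with $\deg q_j=r_j\geq2$.
Every term of $\tau(Q)|_{Q_Z=0}$ has degree at least two.
So the associated graded ring is the ring \eqref{eqn:vertical_ring}, and the leading term of $\widetilde{D}_i$ is $D_i$.

(1)
Consider the $r$ relations $f_j(\xi_j)=q_j$ belonging to the copies of one bundle of rank $r$.
They are linear equations for its Chern classes, with a Vandermonde matrix in the $\xi_j$.
The determinant is a nonzerodivisor of \eqref{eqn:vertical_ring}.
Over $\Q(q)$ that ring is finite-dimensional, so the determinant has an inverse which is a polynomial in the $\xi_j$.
Hence \eqref{eqn:vertical_ring} is generated over $\Q(q)$ by divisors.
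Choose $\ell$ monomials in the $D_i$ that are linearly independent over $\Q[q]$.
The same monomials in the $\widetilde{D}_i$ are linearly independent in $\cA_0$, and so form a basis of $\cA_F$.

The $\widetilde{D}_i$ are topologically nilpotent, and submodules of the finite $\Q[\![Q]\!]$-module $\cA$ are closed.
Therefore the $\widetilde{D}_i$ and the $x_i=\exp(-\widetilde{D}_i)$ generate the same subalgebra.

(2)
Take a nonzero element of the ideal, and let $c_0\in\cA_0$ be the coefficient of its smallest monomial in $Q_Z$.
It suffices to find a multiple of $c_0$ of the form $h(q)\pt_Z$ with $0\neq h\in\Q[\![q]\!]$.
Now $\cA_0$ is free over $N^*(Z)$, whose socle is spanned by $\pt_Z$.
So $c_0$ has a nonzero multiple in $\pt_Z\cA_0\cong\cA_0/N^{>0}(Z)\cA_0$.
The last ring is a domain, since its associated graded ring is $\Q[\xi_1,\dots,\xi_s]$.
It is finite over $\Q[\![q]\!]$, so each of its nonzero ideals contains a nonzero element of $\Q[\![q]\!]$.

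(3)
Let $t=\sum t^a\phi_a$ be a formal point of $N^{\geq2}(Y)$, and let $\widehat{\cA}$ be the quantum ring at $\tau(Q)+t$, with coefficients in $F[\![t]\!]$.
By the divisor equation, it is obtained from the generic quantum ring by an injective substitution.
So it suffices to show that its nilradical $\widehat{\fn}$ satisfies $\widehat{\fn}^{d+1}=0$.

Consider the homomorphism $F[\![t]\!][y_i,y_a]\to\widehat{\cA}$ sending $y_i$ to $\widetilde{D}_i$ and $y_a$ to $\phi_a$.
Give the source the Poisson bracket for which $y_i$ and $y_a$ are the symbols of $Q_i\partial/\partial Q_i$ and $\partial/\partial t^a$.
The kernel is closed under the bracket (cf.\ \cite{HMT}).
Indeed, quantize two of its elements to operators $P,P'$ by means of the quantum connection.
Both vanish modulo $z$, so $[P,P']$ vanishes modulo $z^2$.

By (1) and Nakayama's lemma, the kernel contains elements $y_a-P_a$, where $P_a$ is a polynomial in $y_1,\dots,y_\rho$ over $F[\![t]\!]$.
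The bracket with $y_a-P_a$ induces a derivation $\vartheta_a$ of $\widehat{\cA}$ such that $\vartheta_a(t^b)=\delta_{ab}$.
In characteristic zero, derivations preserve $\widehat{\fn}$, and hence $\widehat{\fn}^{d+1}$.
If an element of $\widehat{\fn}^{d+1}$ has finite positive order in $t$, then some $\vartheta_a$ lowers this order by one.
So if $\widehat{\fn}^{d+1}\neq0$, its image in $\widehat{\cA}/(t)=\cA_F$ is nonzero.
That image lies in $\fn^{d+1}$.
\end{proof}

\subsection{An integral form}

The form $(a,b)\mapsto\Phi_1(a\star b)$ is nondegenerate on $\cA$, as one sees at $Q=0$.
By Lemma \ref{lem:reduction}~(1), a relation $\sum_kh_kx^k=0$ with $h_k\in F$ therefore holds if and only if
\[
\sum_kh_kG_{k+l}(Q,1)=0\quad\text{for all }l.
\]
By Theorem \ref{thm:GT}~(1), this linear system is defined over $F_0=\Frac\Z[\![Q]\!]$.
It follows that $\cA_F=F_0[x]\otimes_{F_0}F$, where $F_0[x]$ denotes the $F_0$-subalgebra generated by $x_1,\dots,x_\rho$.

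Let $n_i\in F_0[x]$ be the nilpotent part of $x_i$.
The $n_i$ generate the ideal $\fn$.
We fix an expression of each $n_i$ as a polynomial in $x_1,\dots,x_\rho$ over $F_0$, and a monic separable polynomial $\chi_i$ over $F_0$ with $\chi_i(x_i-n_i)=0$.
We also fix $0\neq g\in\Z[\![Q]\!]$ such that all these polynomials have coefficients in $\Z[\![Q]\!][g^{-1}]$ and the discriminants of the $\chi_i$ are units of this ring.

\subsection{A $p$-adic estimate}

Let $p>\ell$ be a prime that does not divide $g$ in $\Z[\![Q]\!]$.
Let $\zeta$ be a primitive $p$-th root of unity, and put $\varpi=1-\zeta$.

\begin{proposition}\label{prop:estimate}
Let $b=g^jx^kn_{i_0}n_{i_1}\cdots n_{i_d}$, with $j$ so large that $b$ is a polynomial in $x$ over $\Z[\![Q]\!]$.
Then
\[
\Phi_p(b)\in\varpi^{(d+1)(p+1-\ell)}\,\Z[\zeta][\![Q]\!].
\]
\end{proposition}

\begin{proof}
Let $\fo$ be the strict henselization of the localization of $\Z[\zeta][\![Q]\!]$ at the prime $(\varpi)$, and let $\mathbb{K}=\Frac\fo$.
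The ring $\fo$ is a discrete valuation ring with uniformizer $\varpi$, in which $g(Q^p)$ is a unit.
The substitutions $\sigma_i$ extend to commuting automorphisms of $\fo$ of order $p$ that act trivially on the residue field.

Let $\cD=\mathbb{K}\langle A_1^{\pm1},\dots,A_\rho^{\pm1}\rangle$ be the ring of difference operators, with $A_ih=\sigma_i(h)A_i$.
Define $G\colon\cD\to\mathbb{K}$ by $G(\sum h_kA^k)=\sum h_kG_k(Q,\zeta)$.
It descends to the left $\cD$-module
\[
\cM=\cD/\{P:G(\cD P)=0\}.
\]
By Corollary \ref{cor:GT}~(3), $\dim_{\mathbb{K}}\cM\leq\ell$.
Let $\Lambda\subset\cM$ be the image of the operators with coefficients in $\fo$.
It is stable under all $A_i^{\pm1}$, and $G(\Lambda)\subset\fo$ by Theorem \ref{thm:GT}~(1).
The linear forms $y\mapsto\sigma^{-l}G(A^ly)$ span the dual of $\cM$ and are integral on $\Lambda$.
So $\Lambda$ is a lattice.

For a polynomial $P(Q,x)$ over $\Z[\![Q]\!][g^{-1}]$, write $P^{(p)}=P(Q^p,A^p)$.
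This is a central element of $\cD$ which preserves $\Lambda$.
By Corollary \ref{cor:GT}~(2), it acts as zero on $\cM$ if $P=0$ in $\cA_F$.
We have $\Phi_p(b)=G(b^{(p)})\in\Z[\zeta][\![Q]\!]$, so the proposition is a consequence of the following.

\medskip
\textbf{Claim.} $n_i^{(p)}\Lambda\subset\varpi^{p+1-\ell}\Lambda$ for each $i$.
\medskip

Fix $i$ and drop it from the notation.
The operator $n^{(p)}$ is nilpotent on $\cM$, and $A^p-n^{(p)}$ is annihilated by the polynomial $\chi|_{Q\to Q^p}$.
This polynomial has $\sigma$-invariant coefficients and unit discriminant.
Its roots therefore lie in $\fo$, are distinct modulo $\varpi$, and are fixed by $\sigma$.
So $\Lambda$ is the direct sum of the eigenlattices of $A^p-n^{(p)}$, and these are stable under $A^{\pm1}$.
Let $\Lambda'$ be one of them, of rank $r\geq1$ and with eigenvalue $\kappa\in\fo^\times$.

The operator $A$ multiplies a generator of $\bigwedge^r\Lambda'$ by a unit whose norm under $\sigma$ is $\kappa^r$.
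Since $r\leq\ell<p$, this unit has an $r$-th root $a\in\fo^\times$.
After multiplying $a$ by an $r$-th root of unity, we may assume that $\prod_{j=0}^{p-1}\sigma^j(a)=\kappa$.
Then $C=a^{-1}A$ preserves $\Lambda'$ and satisfies $C^p-1=\kappa^{-1}n^{(p)}$.
Put $\theta=(C-1)/\varpi$.
We have
\begin{equation}\label{eqn:factorization}
\kappa^{-1}n^{(p)}=\prod_{j=0}^{p-1}(C-\zeta^j)=\varpi^p\prod_{j=0}^{p-1}\Bigl(\theta-\frac{\zeta^j-1}{\varpi}\Bigr).
\end{equation}
As $n^{(p)}$ is nilpotent, $\theta$ satisfies a monic equation over $\Z[\zeta]$.
It also satisfies
\[
\theta(hy)=\sigma(h)\theta(y)+\frac{\sigma(h)-h}{\varpi}\,y\qquad(h\in\fo),
\]
and the fraction here lies in $\fo$.
Therefore the $\Lambda_j=\Lambda'+\theta\Lambda'+\dots+\theta^j\Lambda'$ are lattices, and their union $\Lambda_\infty$ is a $\theta$-stable lattice.

We now follow G\'erard and Levelt \cite{GeL}.
The images of the $\Lambda_j$ in the $r$-dimensional space $\Lambda_\infty/\varpi\Lambda_\infty$ form an increasing chain.
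This chain starts with a nonzero subspace, exhausts the space, and is constant as soon as two consecutive terms agree.
By Nakayama's lemma, $\Lambda_\infty=\Lambda_{r-1}\subset\varpi^{1-r}\Lambda'$.
Now \eqref{eqn:factorization} gives $n^{(p)}\Lambda'\subset\varpi^p\Lambda_\infty\subset\varpi^{p+1-r}\Lambda'$, which proves the Claim.
\end{proof}

\subsection{Proof of Theorem \ref{thm:nilpotency}}

By Lemma \ref{lem:reduction}~(3), it suffices to show that $\fn^{d+1}=0$.
Suppose not.
This ideal is spanned over $F$ by finitely many elements $b_1,b_2,\dots$ of the form considered in Proposition \ref{prop:estimate}.
By Lemma \ref{lem:reduction}~(2), there is $c\in\cA\cap\fn^{d+1}$ whose smallest term is $\epsilon\,Q^e\pt_Z$, with $\epsilon\in\Q^\times$.
Clearing denominators does not affect this property, so we may assume that
\[
c=\sum_jh_jb_j,\qquad h_j\in\Q[\![Q]\!].
\]
None of these choices depends on $p$.

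We compute the coefficient of $Q^{pe}$ in $\Phi_p(c)$ in two ways.
By Corollary \ref{cor:GT}~(1), it equals
\[
\epsilon\int_Y\Psi^p(\pt_Z)\td(Y)=\epsilon\,p^d,
\]
because the fibers of $Y\to Z$ have Todd genus one.
On the other hand, $\Phi_p(c)=\sum_jh_j(Q^p)\Phi_p(b_j)$.
Only the monomials of $h_j$ that divide $Q^e$ contribute, and their finitely many coefficients are $p$-integral for large $p$.
By Proposition \ref{prop:estimate}, $\epsilon p^d$ is then divisible by $\varpi^{(d+1)(p+1-\ell)}$.
For large $p$ its $\varpi$-adic valuation is $d(p-1)$, which is smaller.
This is a contradiction.
\qed

\section{Proof of Lemma \ref{lem:local}}\label{sec:proof_of_lemma}

We return to the notation of Section \ref{sec:main}.
We will construct functions of positive degree that vanish only if $\cB^-$ is geometrically local.
We then show that their leading terms involve only variables of nonpositive degree.

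\subsection{Reduction to the vanishing of traces}

Let $e$ be an idempotent of $\cB\otimes\overline{\Frac R}$.
The derivations $\partial_a$ extend to $\overline{\Frac R}$, and \eqref{eqn:flat} gives
\begin{equation}\label{eqn:trace}
\partial_a\tr\bigl(e\star E^{\star j}\star\bigr)=j\tr\bigl(e\star E^{\star(j-1)}\star(a-a_0)\star\bigr).
\end{equation}
Indeed, the derivative of the projector $e\star$ is block off-diagonal, and $\tr(C[a\star,\mu])=0$ whenever $C$ commutes with $a\star$.

Let $u=\tr(e^-\star E\star)/\operatorname{rank}\cB^-$, and define
\[
P_j=\tr\bigl(e^-\star(E-u)^{\star j}\star\bigr)\in R\qquad(j\geq1).
\]
The series $P_j$ is homogeneous of degree $j$.
If $a\in\cB^+$, then \eqref{eqn:trace} gives $\partial_au=-a_0$, and hence
\begin{equation}\label{eqn:constancy}
\partial_aP_j=0\qquad\text{for all }a\in\cB^+.
\end{equation}

It suffices to show that all $P_j$ vanish.
In that case $E-u$ is nilpotent on $\cB^-$, so every character $\chi$ of $\cB^-\otimes\overline{\Frac R}$ has $\chi(E)=u$.
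Applying \eqref{eqn:trace} to the idempotent of $\chi$, we get $\chi(a)=a_0+\partial_au$ for all $a$.
So there is only one character.

\subsection{A first-order computation}

Recall that $e^-\star\eta$ vanishes at $Q_B=\tau=0$.
We need its linear part in some directions.

\begin{lemma}\label{lem:first_order}
At $Q_B=\tau=0$, we have
\[
\partial_b(e^-\star\eta)=0\quad\text{for }b\in N^{\geq2}(B),\qquad \partial_\alpha(e^-\star\eta)=\tfrac12\alpha\quad\text{for }\alpha\in\Prim.
\]
\end{lemma}

\begin{proof}
Let $a\in N^{\geq2}(X_k)$.
By the divisor equation, $\partial_a(\eta\star)=q\partial_q(a\star)$.
So at $Q_B=\tau=0$,
\[
\partial_a(e^-\star\eta)=\eta\star\partial_ae^-+\bigl(q\partial_q(a\star)\bigr)e_0^-.
\]
The left-hand side lies in $\cB_0^-$, because it is the derivative of a section of $\cB^-$ at a point where that section vanishes.
The first term on the right lies in $\cB_0^+$.
So the left-hand side is the projection of the second term to $\cB_0^-$.

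For $a=b$, the operator $b\star$ is the cup product and does not depend on $q$.
For $a=\alpha$, differentiate $\alpha\star e_0^-=\alpha$ and use $q\partial_qe_0^-=\frac12-e_0^-$.
This gives
\[
\bigl(q\partial_q(\alpha\star)\bigr)e_0^-=-\alpha\star\bigl(\tfrac12-e_0^-\bigr)=\tfrac12\alpha.\qedhere
\]
\end{proof}

\subsection{Completion of the proof}

Suppose that $P_j\neq0$ for some $j\geq1$.
Among the monomials $Q_B^\gamma$ occurring in $P_j$, choose one for which $\gamma$ has minimal degree with respect to an ample class.
Let $h(q,\tau)$ be the part of its coefficient that has the lowest order in $\tau$, and let $r$ be this order.

Let $a$ be one of the classes spanning $\cB_0^+$ in Proposition \ref{prop:vertical}~(2), and let $a'$ be its component in $N^{\geq2}(X_k)\otimes\C[q^{\pm1/2}]$.
We apply \eqref{eqn:constancy} to $e^+\star a=a+O(Q_B,\tau)$.
The coefficient of $Q_B^\gamma$, in order $r-1$ in $\tau$, gives $\partial_{a'}h=0$.
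The classes $a'$ span a complement to
\[
\Sigma=N^{\geq2}(B)\oplus\Prim
\]
in $N^{\geq2}(X_k)$, over $\C[q^{\pm1/2}]$.
It follows that the restriction $h|_\Sigma$ is nonzero.

Next we apply \eqref{eqn:constancy} to $e^+\star\eta=\eta-e^-\star\eta$.
We take the coefficient of $Q_B^\gamma$ in order $r$ in $\tau$, and restrict to $\Sigma$.
Write $\tau^b$ and $\tau^\alpha$ for homogeneous coordinates on the two summands of $\Sigma$.
By Lemma \ref{lem:first_order}, we obtain
\[
\Bigl(q\frac{\partial}{\partial q}-\frac12\sum_\alpha\tau^\alpha\frac{\partial}{\partial\tau^\alpha}\Bigr)h|_\Sigma=0.
\]
Therefore $h|_\Sigma$ is a polynomial with constant coefficients in the variables $\tau^b$ and $q^{1/2}\tau^\alpha$.
These variables have negative degrees: $\deg\tau^b\leq-1$, and by Lemma \ref{lem:cohomology},
\[
\deg(q^{1/2}\tau^\alpha)=\frac m2+1-\deg\alpha\leq k+\frac32-(k+2)=-\frac12.
\]
So $\deg h\leq0$.
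Using \eqref{eqn:degrees} and the nefness of $2K_B+\Delta$, we conclude that
\[
j=\deg(Q_B^\gamma h)\leq-\bigl(K_B+\tfrac12\Delta\bigr)\cdot\gamma\leq0.
\]
This contradiction proves Lemma \ref{lem:local}, and with it Theorems \ref{thm:count} and \ref{thm:main}.
\qed

\end{document}
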